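# Uniqueness of positive solutions in convex planar domains beyond pure powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $-\Delta u=f(u)$ with zero Dirichlet data in an arbitrary bounded convex planar domain. We assume that $f\ge0$ and that $F/f$ is convex, where $F$ is the primitive of $f$. We prove that every positive solution has strictly convex level curves and a positive second linearized eigenvalue, and that at most one positive solution is unstable. This gives uniqueness for all superlinear $f$ in the class. The recently proved planar case of Dancer's conjecture is the special case in which $F/f$ is linear. As an application, Temam's plasma problem has exactly one solution in every bounded convex planar domain, for all values of the parameters.

## 1. Introduction

Throughout, $\Omega\subset\mathbb R^2$ is a bounded convex open set, with no regularity assumed, and $\lambda_1$ is its first Dirichlet eigenvalue.

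### Known results

Dancer [3] conjectured that $-\Delta u=u^p$, $p>1$, has exactly one positive solution in $\Omega$ vanishing on $\partial\Omega$. Lin [4] and Brasco–Franzina [5] proved uniqueness of the ground state. Chen, Luo, Peng, Zhong and Zhou [1] proved the conjecture for smooth $\Omega$. Bartolucci, Cosentino, Dutta and Thizy [2] proved it for every $\Omega$. Both proofs compare a solution with the dilates of a ground state, so they depend on the scale invariance of $u^p$.

Less is known without scale invariance.

- Borrelli, Mosconi and Squassina [6] proved concavity of $\int^uF^{-1/2}$ when $F/f$ is convex **and** $\sqrt F$ is concave. The second condition makes the problem sublinear.
- Gallo, Mosconi and Squassina [7] constructed one quasiconcave solution for $f=u^p-u$.
- For general $f$, solutions need not be quasiconcave [8], even when they are stable [9].
- For Temam's plasma problem (Corollary 3 below), uniqueness holds in general domains up to the second Dirichlet eigenvalue [10, 11]. It can fail in nonconvex domains [12]. See [13, 14, 15] for the variational theory, large-parameter asymptotics and recent work.
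- Exact multiplicity for nonlinearities such as $u^p-u^r$ is known in balls [16].

### New results

We assume the following.

> **(H)** $0\le a<b\le\infty$. The function $f:[0,b)\to[0,\infty)$ is locally Lipschitz, vanishes on $[0,a]$ and is positive on $(a,b)$. With $F(t)=\int_0^tf$, the quotient $B=F/f$ is convex on $(a,b)$.

A *solution* is a function $u\in C^2(\Omega)\cap C(\overline\Omega)$ with
$$-\Delta u=f(u),\quad 0<u<b\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .$$
Let $\mu_1(u)<\mu_2(u)\le\cdots$ be the Dirichlet eigenvalues of $L=-\Delta-f'(u)$.

**Theorem 1.** *Assume (H).*

(a) *Every solution $u$ has exactly one critical point, a nondegenerate maximum. For $0<t<\max u$, the set $\{u=t\}$ is a convex curve of positive curvature. The function $W=\int^u(2F)^{-1/2}$ has negative definite Hessian on $\{u>a\}$.*

(b) *Every solution satisfies $\mu_2(u)>0$.*

(c) *At most one solution has $\mu_1<0$, and at most one has $\mu_1>0$.*

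**Theorem 2.** *Assume (H), and that $f(t)$ does not coincide with $\lambda_1t$ near $0$.*

(a) *If $f(t)/t$ is nondecreasing, there is at most one solution. It is nondegenerate and has Morse index one.*

(b) *If $a=0$ and $f$ is smooth on $(0,b)$, there are at most two solutions. If there are two, they are ordered and nondegenerate; the larger has Morse index zero and the smaller has Morse index one.*

The excluded case has a continuum of solutions. For $f=t^p$ we have $B=t/(p+1)$, and we recover the main theorems of [1] and [2]. Our proof does not use those theorems or the uniqueness of ground states.

**Corollary 3 (plasma problems).**

(a) *For all $\lambda,I>0$ there is exactly one pair $(v,c)$, $c\in\mathbb R$, with*
$$-\Delta v=\lambda v_+\ \text{ in }\Omega,\qquad v=c\ \text{ on }\partial\Omega,\qquad \lambda\int_\Omega v_+=I .$$
*For $\lambda>\lambda_1$ the free boundary $\{v=0\}$ is a convex curve of positive curvature.*

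(b) *For all $p>1$, $a\ge0$ and $\lambda>0$, the Dirichlet problem for $-\Delta u=\lambda(u-a)_+^p$ has exactly one positive solution.*

**Corollary 4.** *Let $\lambda>0$. There is at most one solution for $f=\lambda t^p/(1+t)$ with $p\ge2$. There are at most two for $f=\lambda(t^p-t^r)$ with $1<p<r$, and for $f=\lambda e^{-1/t}$.*

To my knowledge, Theorems 1 and 2 were previously known only for pure powers and in the sublinear case. They do not cover higher dimensions or $f=t^p+\lambda t$.

### Method and credit

Section 3 shows that a pointwise inequality $E\ge0$ implies Theorem 1(a) and (b). The tool is a Poincaré inequality in hodograph coordinates, suggested by Hilbert's spectral form of Minkowski's quadratic inequality.

Sections 4 and 5 prove $E\ge0$ for every solution. We take the boundary function $k$ and the comparison of Hessians from [1, 2]; that comparison goes back to Hopf and to Gálvez and Mira (see [17]). Continuation in $k$ comes from [1]. There are two new ingredients. A maximum principle produces a foliation by exact solutions, which replaces the missing dilations. Nonsmooth domains and nonlinearities are then handled by placing all approximation errors in a disc where $E<0$.

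## 2. Preliminaries

Besides standard elliptic theory [18] and the Leray–Schauder degree, we use three facts.

- **(G)** [19, Theorem 3.2.1.2] The operator $G=(-\Delta)^{-1}$ maps $L^2(\Omega)$ boundedly into $H^2\cap H^1_0$, hence compactly into $C(\overline\Omega)$.
- **(HW)** [20] Let $\phi\not\equiv0$ solve $\Delta\phi+V\phi=0$ in a planar domain, with $V$ bounded, and let $\phi(0)=0$. Then $\phi=p+o(|x|^d)$ and $\nabla\phi=\nabla p+o(|x|^{d-1})$, where $p\ne0$ is a homogeneous harmonic polynomial of degree $d\ge1$. In particular, unique continuation holds.
- **(S)** [21] A $C^1$ function with $|\bar\partial\Theta|\le C|\Theta|$ in a planar domain either vanishes identically or has only isolated zeros, each of positive index.

Since $(\log F)'=1/B$ and $F(a)=0$, the function $1/B$ is not integrable at $a$. Hence $B(a+)=0$. Put $B=0$ on $[0,a]$. Then $B$ is convex and nondecreasing, $Bf=F$, and $f$ is differentiable outside a countable set. In fixed point arguments we put $f=0$ on $(-\infty,0)$.

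Let $u$ be a solution and $M=\max u$. Then $M>a$, and $u\in H^2\cap H_0^1\cap W^{3,r}_{\rm loc}$ for all $r<\infty$. Each directional derivative $u_e$ is a nonzero solution of $Lu_e=0$. By (HW) the critical set of $u$ is null, and hence so is each level set. Thus $f'(u)\in L^\infty$ is well defined.

By dominated convergence, $v\mapsto Gf(v)$ is differentiable at $u$ in $C(\overline\Omega)$. If $u$ is nondegenerate with Morse index $i$, its fixed point index is $(-1)^i$. Almost every point of $\partial\Omega$ has an interior tangent disc, so $\partial_\nu u<0$ a.e. by Hopf's lemma.

Where $\nabla u\ne0$, write
$$\nabla u=-qn,\quad q>0,\quad n=(\cos\theta,\sin\theta),\quad \tau=(-\sin\theta,\cos\theta).$$
The curvature of the level curves is $\kappa=\theta_\tau$. Symmetry of $D^2u$ and the equation give
$$q_\tau=q\theta_n,\qquad q_n+q\theta_\tau=f(u).\tag{2.1}$$
The expression $\kappa q^3=-(u_2^2u_{11}-2u_1u_2u_{12}+u_1^2u_{22})$ makes sense everywhere. Define
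$$P=\tfrac12q^2+F(u),\qquad E=2B(u)\det D^2u+\kappa q^3 .$$
On $\{u>a\}$ put
$$N_u=D^2u-\frac{\nabla u\otimes\nabla u}{2B(u)}=\sqrt{2F(u)}\;D^2W .$$
Then $\det N_u=E/(2B)$ and $\operatorname{tr}N_u<0$. So $E\ge0$ implies $N_u\le0$ on $\{u>a\}$, and $\kappa\ge0$ at every noncritical point.

Finally, regard $g=\sqrt{2F}/f$ as a function of $W$. Then
$$\Delta W=-\frac{1+|\nabla W|^2}{g(W)},\qquad g'(W)=2B'(u)-1.\tag{2.2}$$
In particular, $g$ is convex.

## 3. Consequences of $E\ge0$

**Proposition 3.1.** *A solution with $E\ge0$ satisfies Theorem 1(a) and (b).*

For functions of $(P,\theta)$ write
$$\mathcal D(Y,Z)=Y_{PP}+Z_{\theta\theta}+Z .$$

**Lemma 3.2.** *Let $Y,Z>0$ be smooth on $[P_1,P_2]\times S^1$, with $\mathcal D(Y,Z)\le0$. Then every $C^1$ function $\psi$, with mean $\bar\psi$, satisfies*
$$\iint \frac YZ\,\psi_P^2+\psi_\theta^2\ \ge\ \iint(\psi-\bar\psi)^2 .$$

*Proof.* Otherwise there are $\mu\in(0,1)$ and $\psi\ne0$ with
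$$\Big(\frac YZ\psi_P\Big)_P+\psi_{\theta\theta}+\mu\psi=0,$$
and $\psi_P=0$ at both ends. Differentiating in $P$, we see that $y=\psi_P/Z$ solves
$$(Yy)_{PP}+(Zy)_{\theta\theta}+\mu Zy=0$$
with zero boundary values. The zero-order coefficient $Y_{PP}+Z_{\theta\theta}+\mu Z$ is negative, so $y=0$ by the maximum principle. Then $\psi=\psi(\theta)$, and $\mu$ is the square of an integer, a contradiction. ∎

*Proof of Proposition 3.1.*

**Step 1: there is one critical point.** If $t$ is a regular value, every component of $\{u>t\}$ has nonnegative boundary curvature and so is convex. By Sard's theorem and increasing unions, this holds for all $t\in(0,M)$.

Suppose two closed discs lie in different components of some $\{u>t\}$. Let $t_*\le t$ be the supremum of the levels at which they lie in one component. Then $u\ge t_*$ on their convex hull, and $u>t_*$ in its interior because $u$ is superharmonic. So the discs lie in one component at a level above $t_*$, which is absurd. Hence all superlevel sets are convex.

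Suppose $\nabla u(x)=0$ and $u(x)=t<M$. Quasiconcavity gives $D^2u(x)\le0$. The convex set $\{u\ge t\}$ contains a sector with vertex $x$, and on this sector the form $D^2u(x)$ is nonnegative. So $D^2u(x)=0$, whence $f(t)=0$ and $t\le a$. By the minimum principle, $x$ is a boundary point of $\{u\ge t\}$. Thus $u$ is harmonic and less than $t$ in an open half-disc centred at $x$. This contradicts Hopf's lemma.

If $\{u=M\}$ contained a segment of direction $e$, then $u_e$ and $\nabla u_e$ would vanish on it, contrary to (HW). So there is a single critical point $x_0$. Put $\Omega'=\Omega\setminus\{x_0\}$.

**Step 2: $(P,\theta)$ are local coordinates on $\Omega'$.** By (2.1),
$$P_\tau=q^2\theta_n,\qquad P_n=-q^2\theta_\tau .$$
So $\nabla P\perp\nabla\theta$, $|\nabla P|=q^2|\nabla\theta|$, and $dP\,d\theta=q^2|\nabla\theta|^2dx$.

Suppose $\nabla\theta=0$ at a point. Take it as the origin, with $\tau=e_1$ there. Then $u_1$ vanishes to order $d\ge2$, and (HW) gives
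$$-\kappa q^3=u_2(0)^2\,\partial_1p+o(|x|^{d-1}).$$
The polynomial $\partial_1p$ changes sign, contrary to $\kappa\ge0$. So $(P,\theta)$ are local coordinates, of class $W^{2,r}$.

We have $x_P=\nabla P/|\nabla P|^2$ and $x_\theta=\nabla\theta/|\nabla\theta|^2$. It follows that
$$\tau\cdot dx=qu_P\,d\theta-q^{-3}u_\theta\,dP .$$
Also $d(\tau\cdot dx)=-d\theta\wedge(n\cdot dx)=q^{-1}d\theta\wedge du$. Therefore
$$(qu_P)_P+(q^{-3}u_\theta)_\theta+u_P/q=0 .\tag{3.1}$$

From $\nabla P=-(\operatorname{cof}D^2u)\nabla u$ we get $\nabla P\cdot\nabla u=\kappa q^3$ and $|\nabla P|^2=f\kappa q^3-q^2\det D^2u$. Hence
$$u_P=\frac{\kappa q^3}{|\nabla P|^2},\qquad J:=Pu_P-B(u)=\frac{q^2E}{2|\nabla P|^2}\ge0 .\tag{3.2}$$

**Step 3: a differential inequality.** Let $R(t,P)=\sqrt{2(P-F(t))}$, so that $R\ge q>0$ for $0\le t\le u$. For a bounded function $\gamma$ on $[0,M]$ put
$$A_\gamma=\int_0^{u}\gamma(t)R\,dt,\qquad C_\gamma=\int_0^{u}\gamma(t)R^{-3}dt .$$
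If $\gamma$ is smooth, then
$$(A_\gamma)_{PP}=(\gamma(u) qu_P)_P+\gamma(u) u_P/q-C_\gamma,\qquad (C_\gamma)_{\theta\theta}=(\gamma(u) q^{-3}u_\theta)_\theta .$$
So (3.1) gives
$$\mathcal D(A_\gamma,C_\gamma)=\omega_\gamma:=\gamma'(u)\,(qu_P^2+q^{-3}u_\theta^2).$$
By approximation, $\mathcal D(A_\gamma,C_\gamma)\ge0$ in distributions for every bounded nondecreasing $\gamma$.

Now let $\gamma\ge0$ be smooth and nondecreasing, and set
$$Y_\gamma=P\partial_PA_\gamma-\tfrac12A_\gamma-A_{\gamma B'},\qquad Z_\gamma=P\partial_PC_\gamma+\tfrac32C_\gamma-C_{\gamma B'} .$$
We have $\partial_P^2(P\partial_P-\frac12)=(P\partial_P+\frac32)\partial_P^2$. By (H), $\gamma B'$ is nondecreasing. Hence
$$\mathcal D(Y_\gamma,Z_\gamma)\le(P\partial_P+\tfrac32)\,\omega_\gamma .\tag{3.3}$$
Using $Bf=F=P-R^2/2$, we find
$$\partial_t(BR)=(B'+\tfrac12)R-PR^{-1},\qquad \partial_t(BR^{-3})=(B'-\tfrac32)R^{-3}+3PR^{-5}.$$
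Integration by parts therefore yields
$$Y_\gamma=\gamma(u)\,qJ+\int_0^u\gamma'BR\,dt,\qquad Z_\gamma=\gamma(u)\,q^{-3}J+\int_0^u\gamma'BR^{-3}dt .\tag{3.4}$$

**Step 4: proof of (a).** Taking $\gamma=1$ gives $\mathcal D(qJ,q^{-3}J)\le0$. So $J\in W^{1,r}_{\rm loc}$ is a nonnegative supersolution of an elliptic equation in divergence form with locally bounded coefficients. By the weak Harnack inequality [18, Theorem 8.18], either $J>0$ or $J\equiv0$ on $\Omega'$.

The second case would give $\det D^2W\equiv0$ near the strict maximum point $x_0$. This is impossible, because $\nabla W$ maps every neighbourhood of $x_0$ onto a neighbourhood of $0$. So $J>0$, and by (3.2) the functions $E$, $u_P$ and $\kappa$ are positive on $\Omega'$.

If $D^2u(x_0)e=0$ for some $e\ne0$, then (HW) gives at least four zeros of $u_e$ on each level curve near $x_0$. Since $\kappa>0$, there are only two. This proves (a).

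**Step 5: a Poincaré inequality.** Let $P_*=F(M)$ and $\mathcal C=(0,P_*)\times S^1$. The map $(u,\theta):\Omega'\to(0,M)\times S^1$ is a diffeomorphism, and $u_P>0$. So $(P,\theta)$ maps $\Omega'$ diffeomorphically onto an open set
$$\mathcal O=\{P_0(\theta)<P<P_*\}\subset\mathcal C .$$
In particular,
$$P\le F(M)\quad\text{in }\Omega.\tag{3.5}$$

Take $\gamma=0$ near $0$ and $\gamma=1$ on $[\delta,M]$. The functions of Step 3 then vanish near the boundary of $\mathcal O$ in $\mathcal C$. Extend them by zero, so that (3.3) holds on $\mathcal C$. Put
$$X(P,\theta)=\frac12\int_P^{P_*}(P+P')\,\omega_\gamma(P',\theta)\,dP'\ \ge0 .$$
Then $X_{PP}=-(P\partial_P+\frac32)\omega_\gamma$, and $X=0$ where $u\ge\delta$. Thus $Y_\gamma+X$ and $Z_\gamma$ are continuous and nonnegative, and $\mathcal D(Y_\gamma+X,Z_\gamma)\le0$.

Mollify this pair and add $\varepsilon(P_*^2-P^2,\,1)$. Lemma 3.2 applies to the result on compact subcylinders. As $\delta\to0$, formula (3.4) and $B(0)=0$ show that $(Y_\gamma+X)/Z_\gamma\to q^4$ locally uniformly in $\mathcal O$. Passing to the limit gives
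$$\iint_{\mathcal C}q^4\psi_P^2+\psi_\theta^2\ \ge\ \iint_{\mathcal C}(\psi-\bar\psi)^2\tag{3.6}$$
for every $\psi\in C^1(\overline{\mathcal C})$ such that $\psi_P$ has compact support in $\mathcal O$.

**Step 6: $\mu_2\ge0$.** Let $Q(w,w')=\int_\Omega\nabla w\cdot\nabla w'-f'(u)ww'$. The $n$-component of $L(qn)=0$ reads $Lq=-q|\nabla\theta|^2$. Hence, if $\psi$ has compact support in $\mathcal O$,
$$Q(q\psi,q\tilde\psi)=\int_\Omega q^2\big(\nabla\psi\cdot\nabla\tilde\psi-|\nabla\theta|^2\psi\tilde\psi\big)=\iint q^4\psi_P\tilde\psi_P+\psi_\theta\tilde\psi_\theta-\psi\tilde\psi .$$
Apply (3.6) to $w/q+\phi(\theta)$, where $w\in C_c^1(\Omega')$ and $\phi\in C^1(S^1)$. This gives
$$Q(w,w)+2Q(w,q\phi(\theta))+P_*\!\int_{S^1}(\phi'^2-\phi^2)+\frac{\big(P_*\int_{S^1}\phi-Q(w,q)\big)^2}{2\pi P_*}\ \ge\ 0 .\tag{3.7}$$
Both $q$ and $q\phi(\theta)$ are Lipschitz functions of $\nabla u$, so they lie in $H^1(\Omega)$. Points have zero capacity, so (3.7) extends to all $w\in H^1_0(\Omega)$.

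With $\phi=0$ we get $Q(w,w)\ge0$ whenever $Q(w,q)=0$. Hence $\mu_2\ge0$.

**Step 7: $\mu_2>0$.** This step adapts the nodal argument of [4, 5]. Suppose $\mu_2=0$, with eigenfunction $w$, and let $\varphi_1$ be the first eigenfunction. Then $Q(w,q)=0$, since otherwise some $\varphi_1+cw$ would contradict Step 6. Inserting $cw$ in (3.7), for all $c\in\mathbb R$, gives
$$0=Q(w,q\phi(\theta))=\int_{\partial\Omega}\phi(\nu)\,|\partial_\nu u|\,\partial_\nu w\,ds\qquad\text{for all }\phi\in C^1(S^1).\tag{3.8}$$

Since $w\in H^2$, for a.e. $y\in\partial\Omega$ the normal is unique and
$$w(y+\varepsilon(x_0-y))=\varepsilon\,\partial_\nu w(y)\;\nu\cdot(x_0-y)+o(\varepsilon).$$
Let $\Gamma_\pm$ be the set of such points at which $\mp\partial_\nu w>0$. Each point of $\Gamma_\pm$ is the endpoint of a segment in $\{\pm w>0\}$. These two nodal sets are connected, by Courant's theorem. So no four points of $\partial\Omega$ alternate between $\Gamma_+$ and $\Gamma_-$.

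It follows that $\nu(\Gamma_+)$ and $\nu(\Gamma_-)$ share at most two points. Indeed, three common normals would give three disjoint boundary segments, each with endpoints of opposite type, and hence four alternating points.

By (3.8), the Gauss map sends the positive and negative parts of $|\partial_\nu u|\,\partial_\nu w\,ds$ to the same measure. That measure is carried by at most two points. So $\partial_\nu w=0$ a.e. outside two segments, and in particular on an open arc. The extension of $w$ by zero across this arc is a weak solution. Then $w\equiv0$ by (HW), a contradiction. ∎

## 4. A foliation by exact solutions

Call $f$ *regular* if it satisfies (H) with $a=0$ and $b=\infty$, and in addition:

- $f$ is smooth on $[0,\infty)$;
- $f=ct^m$ near $0$, for some integer $m\ge2$;
- $B'$ is a constant $\ge1$ near $\infty$.

Then $f$ is bounded and $F(\infty)=\infty$. **In this section $f$ is regular.**

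An *oval* is a bounded convex domain $D$ with smooth boundary of positive curvature. If $v\in C^\infty(\overline D)$ vanishes on $\partial D$, put
$$k_v(\theta)=\frac{q^2}{2\kappa}\quad\text{at the boundary point with outer normal }n(\theta).$$
Integration by parts gives
$$\int_{S^1}k_v\,n\,d\theta=\int_D(\Delta v+f(v))\nabla v\,dx .\tag{4.1}$$
Call a smooth function $k>0$ on $S^1$ *admissible* if $\int kn\,d\theta=0$.

A *model* is a solution on an oval with $E\ge0$. By Proposition 3.1 and Hopf's lemma, a model has $E>0$ on $\overline D$.

**Existence of a model.** Take the radial solution $v$ with $v(0)$ so small that $f=ct^m$ on its range. It reaches zero, since positive superharmonic functions on $\mathbb R^2$ are constant. The increasing function $y=v^{-(m-1)/2}$ satisfies
$$y\,(y''+y'/r)=c_1+c_2y'^2,\qquad c_1>0,\ c_2>1 .$$
In particular $y''(0)>0$. At a first zero of $y''$ the equation gives $y>ry'$. Its derivative then gives $y'''=y'(y-ry')/(r^2y)>0$, which is impossible. So $y$ is convex, and $v$ is a model.

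**Hodographs.** On $\mathcal H=([0,\infty)\times\mathbb R^2)\setminus\{0\}$ consider
$$P(t,y)=F(t)+\tfrac12|y|^2,\qquad \mathcal X=2B(t)\,\partial_t+y\cdot\partial_y .$$
We have $\mathcal XP=2P$. So the flow of $\mathcal X$ identifies $\mathcal H$ with $\mathbb D\times\mathbb R$, where $\mathbb D=\{P=1\}$ is a closed disc and the second coordinate is the *height* $\frac12\log P$. The quantity $\xi=y/\sqrt{2F(t)}$ is constant on orbits, and is a coordinate on the interior of $\mathbb D$.

The hodograph $\Sigma_v=\{(v(x),\nabla v(x)):x\in\overline D\}$ of a model is a smooth graph over $\mathbb D$. In the interior this holds because $D^2W<0$ and $W\to-\infty$ at $\partial D$, so that $\xi=\nabla W$ is a diffeomorphism $D\to\mathbb R^2$. Near $\partial D$, the pair $(t,\theta)$ with $t=v$ gives coordinates. There $\Sigma_v$ is the surface $|y|=q(t,\theta)$, which is transversal to $\mathcal X$ at $t=0$.

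In these coordinates (2.1) gives $qq_t+f=\kappa(q^2+q_\theta^2)/q$. Hence
$$k_v=\frac{q^2+q_\theta^2}{2q_t}\quad\text{and}\quad q_t>0\qquad\text{at }t=0.\tag{4.2}$$

**Lemma 4.1.** *Let $v_\varepsilon$ be a smooth family of functions on smoothly varying ovals, vanishing on their boundaries. Suppose that $v_0$ is a model and that $\partial_\varepsilon(\Delta v_\varepsilon+f(v_\varepsilon))=0$ at $\varepsilon=0$. Let $\zeta:\mathbb D\to\mathbb R$ and $\dot k$ be the derivatives at $\varepsilon=0$ of the height of $\Sigma_{v_\varepsilon}$ and of $k_{v_\varepsilon}$. Then $|\zeta|\le\max|\dot k/k|$. If $\dot k>0$, then $\zeta>0$ on $\mathbb D$.*

*Proof.* The hodographs remain graphs for small $\varepsilon$, since $E>0$ on $\overline D$ is an open condition.

*Interior.* Write $z=\log\sqrt{2F(v)}$ as a function of $\xi=\nabla W$, so that $\zeta=\dot z$. Put $H=-g(W)D^2W>0$, and note that $dz/dW=1/g$. Taking the gradient and the Laplacian of $z(\nabla W(x))$, and using (2.2), we obtain
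$$H\nabla z=-\xi,\qquad\operatorname{tr}H=1+|\xi|^2,\tag{4.3}$$
$$\operatorname{tr}(H^2D^2z)=\beta(z)\,\Pi+|\xi|^2-1,\qquad \Pi=|\xi|^2+(1+|\xi|^2)\,\xi\cdot\nabla z .\tag{4.4}$$
Here $\beta(z)=1-2B'(v)$, so $\beta'\le0$ by (H). By (4.3),
$$\Pi=|\xi|^2-(\operatorname{tr}H)\,\xi\cdot H^{-1}\xi\le0 .$$

These identities hold to first order in $\varepsilon$. Differentiating (4.3) gives $\operatorname{tr}\dot H=0$ and $\dot H\nabla z=-H\nabla\zeta$. A traceless symmetric $2\times2$ matrix is a multiple of an isometry, and $|\nabla z|\ge|\xi|/\operatorname{tr}H$. So $|\xi|\,\|\dot H\|\le C|\nabla\zeta|$ locally.

Also, (4.3) gives $HD^2z=-I+O(|\xi|)$. Since $\dot H$ is traceless,
$$\operatorname{tr}\big((\dot HH+H\dot H)D^2z\big)=O(|\xi|\,\|\dot H\|)=O(|\nabla\zeta|)$$
locally, including near $\xi=0$. Differentiating (4.4) therefore gives
$$\operatorname{tr}(H^2D^2\zeta)+\mathbf b\cdot\nabla\zeta-(\beta'\Pi)\,\zeta=0,$$
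with $\mathbf b$ locally bounded and $\beta'\Pi\ge0$. By the strong maximum principle, a nonnegative maximum or a nonpositive minimum of $\zeta$ is attained on $\partial\mathbb D$.

*Boundary.* Near $t=0$ we have $\dot q=\zeta\,(q-2Bq_t)$. At a boundary point with $\zeta_\theta=0$, differentiating (4.2) gives
$$\dot k/k=(1+2B'(0))\,\zeta-(q/q_t)\,\zeta_t .$$
At a nonnegative maximum, $\zeta_t\le0$, so $\zeta\le\dot k/k$. At a nonpositive minimum, likewise, $\zeta\ge\dot k/k$. Both claims follow. ∎

**Lemma 4.2.** *Let $k_s$ be a smooth path of admissible functions, with $s$ in an interval. Suppose $k_{s_0}=k_v$ for a model $v$. Then $v$ extends to a smooth path of models $v_s$ with $k_{v_s}=k_s$, unique up to translations.*

*Proof. Local continuation.* Describe nearby domains by their support functions $h\in C^{3,\alpha}(S^1)$, normalized by $\int hn\,d\theta=0$. The boundary point with normal $n$ is $hn+h'\tau$, and $1/\kappa=\rho:=h+h''$. Pull functions back to $D$ by $C^{2,\alpha}$ diffeomorphisms that depend affinely on $h$ and match boundary points with equal normals. Consider the smooth map
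$$(h,v,c)\mapsto\Big(\Delta v+f(v),\ \tfrac12q^2\rho+c\cdot n\Big)\in C^{\alpha}(\overline D)\times C^{1,\alpha}(S^1).$$
Here $v\in C^{2,\alpha}$ has zero boundary values, $c\in\mathbb R^2$, and $f$ is extended smoothly to $t<0$.

Let $w$ be the variation of $v$ at a fixed point of the plane, so that $w=q\dot h$ on $\partial D$. The derivative of the map is
$$\Big(-Lw,\ \tfrac12q^2(\dot h+\dot h'')+q\rho\,\dot q+\dot c\cdot n\Big),\qquad \dot q=-\partial_\nu w-D^2v(n,\dot hn+\dot h'\tau).$$
Write $w$ as $w_0$ plus a $C^{3,\alpha}$ extension of $q\dot h$. Modulo compact operators, the derivative is the triangular operator
$$(w_0,\dot h)\mapsto\big(\Delta w_0,\ \tfrac12q^2\dot h''-q\rho\,\partial_\nu w_0\big).$$
The two constraints on $h$ are balanced by the two unknowns $c$. So the derivative is Fredholm of index zero.

An element of its kernel is smooth by bootstrapping. By (4.1) it has $\dot c=0$, and hence $\dot k=0$. Lemma 4.1 gives $\zeta=0$, so $\dot q=0$ and $\dot h+\dot h''=0$. The normalization forces $\dot h=0$. Then $w=\partial_\nu w=0$ on $\partial D$, and $w=0$ by unique continuation.

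The inverse function theorem now gives a locally unique continuation. It has $c=0$ by (4.1), and it consists of models because $E>0$ is an open condition. It is smooth, since the argument works in every higher Hölder class.

*Compactness.* On $\partial\mathbb D$ we have $\zeta=\dot q/q$. By Lemma 4.1, on bounded ranges of $s$ the boundary values of $q$ stay between two positive constants. Hence so does $\rho=2k_s/q^2$.

The domains are therefore uniformly bounded and uniformly $C^{1,1}$. As $f$ is bounded, $v_s$ is bounded in $C^{1,\alpha}$. A $C^{j,\alpha}$ bound on $v_s$ bounds $q$ and $\rho$ in $C^{j-1,\alpha}$. This in turn bounds the domain and $v_s$ in $C^{j+1,\alpha}$.

So the path is precompact in $C^\infty$. Its limits are solutions on ovals with $E\ge0$, that is, models. Local continuation at such a limit extends the path to the whole interval. ∎

**Lemma 4.3.** *Let $k$ be admissible and $\Lambda>0$. There is a smooth path of models $v_s$, $s\le s_1$, with $k_{v_s}=e^sk$, whose hodographs smoothly foliate a neighbourhood of $\{P\le\Lambda\}$ in $\mathcal H$. Their heights have positive derivative in $s$.*

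*Proof.* In a model, $P$ increases with $v$ at fixed $\theta$, so $P$ attains its minimum on $\partial D$.

*A large leaf.* Start from the radial model and let its constant $k$ increase to $\infty$. By uniqueness in Lemma 4.2 the models stay radial. By Lemma 4.1 the boundary value of $q$ increases. We claim that it tends to $\infty$.

Otherwise the radius $R=2k/q^2$ tends to $\infty$. Since $P$ has a fixed positive lower bound, so does $|v'|$ where $v$ is small. Hence $v\ge c>0$ for $r\le R-C$. The Pohozaev identity $2\int F(v)=\pi R^2q^2$ gives $v\le C$ for $r\ge R/2$. Then $2\pi Rq=\int f(v)\ge c'R^2$, a contradiction.

Choose a radial model with $q^2/2>\Lambda$ on the boundary. Choose $s_1$ such that $e^{s_1}k$ exceeds its constant boundary function, and continue the model along the segment joining these two functions. By Lemma 4.1 the height increases. So we reach a model $v_{s_1}$ with $P>\Lambda$ everywhere.

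*Small leaves.* Now continue along $e^sk$, $s\le s_1$. The heights have positive $s$-derivative by Lemma 4.1. In view of (3.5), it remains to show that $M_s=\max v_s\to0$ as $s\to-\infty$.

Put the maximum point at $0$ and extend $v_s$ by zero. By (3.5) these functions are uniformly bounded and uniformly Lipschitz. The distribution $\Delta v_s+f(v_s)$ is arclength on $\partial D_s$ with density $q$. By convexity and Cauchy–Schwarz, its mass in a disc of radius $r$ is at most
$$\Big(4\pi r\,e^s\int_{S^1} k\Big)^{1/2}\to0 .$$
A subsequential limit is thus a nonnegative solution of $-\Delta v=f(v)$ on $\mathbb R^2$. It is superharmonic, hence constant, hence zero. So $M_s\to0$. ∎

## 5. Every solution satisfies $E\ge0$

**Lemma 5.1.** *Let $f$ be regular, $D$ an oval and $U\Subset D$ a disc. Let $u\in C^\infty(\overline D)$ be positive in $D$ and zero on $\partial D$, with*
$$-\Delta u=f(u)+\chi,\qquad\chi\in C_c^\infty(U),\qquad\int\chi\nabla u=0 .$$
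*Then the following cannot hold at every point of $\overline U$: $\nabla u\ne0$, and the largest eigenvalue of $N_u$ exceeds $|\chi|$.*

*Proof.* Suppose it does. By Hopf's lemma and (4.1), $k=k_u$ is admissible. Apply Lemma 4.3 with $\Lambda=\max P(u,\nabla u)$.

Let $S(t,y)$ be the parameter of the leaf through $(t,y)$. Let $\mathcal M(t,y)$ be the Hessian of that model at the point where its value is $t$ and its gradient is $y$. Both functions are smooth up to $t=0$, and $\mathcal XS>0$. Since $S$ is constant on leaves,
$$S_t\,y+\mathcal MS_y=0 .\tag{5.1}$$
So $S_y\ne0$ when $y\neq0$. At $y=0$ we have $\mathcal M<0$, and therefore
$$S_y=0,\qquad S_t>0,\qquad S_{yy}=-S_t\mathcal M^{-1}.$$

On $\overline D$ define
$$\sigma=S(u,\nabla u),\qquad\eta=S_y(u,\nabla u),\qquad T=D^2u-\mathcal M(u,\nabla u).$$
Then $\operatorname{tr}T=-\chi$, and (5.1) gives
$$\nabla\sigma=T\eta,\qquad\Delta\sigma=\eta\cdot\operatorname{div}T+\operatorname{tr}(T\,D\eta).\tag{5.2}$$

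Models have $N_v<0$, so $T\ge N_u$. On $\overline U$ the largest eigenvalue of $T$ thus exceeds $|\operatorname{tr}T|$. Hence $\det T<0$ on $\overline U$.

Outside $\operatorname{supp}\chi$, compute $\operatorname{div}T$ by the chain rule and subtract the same expression for the matching model, which vanishes. This gives
$$(\operatorname{div}T)_i=-\sum_{j,l}\partial_{y_l}\mathcal M_{ij}\,T_{lj}.$$
So $\Theta=\frac12(T_{11}-T_{22})-iT_{12}$ satisfies $|\bar\partial\Theta|\le C|\Theta|$ there. As $\Theta\ne0$ on $\overline U$, fact (S) shows that all zeros of $\Theta$ in $D$ are isolated and have positive index.

*Claim: $\sigma$ has no local maximum in $D$.* Let $x_1$ be one. Then $T\eta=0$ at $x_1$, so $x_1\notin\overline U$. Near $x_1$ the matrix $T$ is traceless, and $|\nabla\sigma|=\|T\|\,|\eta|$.

If $\nabla u(x_1)\ne0$, then (5.2) gives $|\Delta\sigma|\le C|\nabla\sigma|$ near $x_1$.

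If $\nabla u(x_1)=0$, then at $x_1$
$$D\eta=-S_t(I+\mathcal M^{-1}T),\qquad 0\ge\Delta\sigma=-S_t\operatorname{tr}(T\mathcal M^{-1}T).$$
This forces $T(x_1)=0$. So $D\eta(x_1)$ is a nonzero multiple of $I$, and $|\eta|\asymp|x-x_1|$. Since $T$ is traceless, (5.2) again gives $|\Delta\sigma|\le C\|T\||\eta|=C|\nabla\sigma|$.

In both cases the strong maximum principle makes $\sigma$ constant near $x_1$. Then $T$ vanishes on an open set, which is impossible. This proves the claim.

The maximum of $\sigma$ is therefore attained only on $\partial D$. Near $\partial D$ we have $|\Delta\sigma|\le C|\nabla\sigma|$. So at a maximum point Hopf's lemma gives $T\eta=c\nu$ with $c>0$, whence $cT\nu=\|T\|^2\eta$. On $\partial D$ we have $0<\mathcal XS=-q\,\eta\cdot\nu$. Hence $T(\nu,\nu)<0$ at that point.

At every boundary point, $D^2u(\tau,\tau)=-\kappa q=-q^3/(2k)$. The matching model has the same $q$ and $\theta$, with $e^\sigma k$ in place of $k$. Therefore
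$$T(\nu,\nu)=-T(\tau,\tau)=\frac{q^3}{2k}\,(1-e^{-\sigma})\quad\text{on }\partial D .$$
It follows that $\max\sigma<0$, and then that $T(\nu,\nu)<0$ on all of $\partial D$.

But $T(\nu,\nu)=\operatorname{Re}(e^{2i\theta}\Theta)$. So $\Theta$ has winding number $-2$ along $\partial D$, although all its zeros have positive index. This is a contradiction. ∎

**Lemma 5.2.** *Let $f$ satisfy (H) and let $a<t_1<b$. There are regular $f_j$ converging uniformly to $f$ on $[0,t_1]$, with $B_j\to B$ uniformly there. They are uniformly Lipschitz on compact subsets of $[0,t_1]\setminus\{a\}$.*

*Proof.* Choose $B_j$ with $B_j(0)=0$ and with $B_j'$ smooth and nondecreasing. Require that $B_j'=1/(m_j+1)$ near $0$ for some integer $m_j\ge2$, that $B_j'$ is a constant $\ge1$ near $\infty$, and that $B_j'\to B'$ boundedly a.e. on $[0,t_1]$. Put
$$F_j(t)=F(t_1)\exp\int_{t_1}^t\frac{ds}{B_j(s)},\qquad f_j=F_j'=F_j/B_j .$$
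Then $f_j$ is regular and $f_j'=(1-B_j')F_j/B_j^2$. The claims are clear on compact subsets of $(a,t_1]$.

We have $B'(a+)<1$, since otherwise $f$ would be nonincreasing on $(a,b)$. So for small $\delta>0$ and large $j$, the function $f_j$ is nondecreasing on $[0,a+\delta]$. It is bounded there by $f_j(a+\delta)$, which tends to $f(a+\delta)$. This gives uniform convergence.

If $0<a'<a$, then $B_j'\le\frac12$ on $[0,a']$ for large $j$, so $F_j/B_j^2$ is nondecreasing there. Hence $0\le f_j'(t)\le2f_j'(t')$ for $t\le t'\le a'$. Integrating in $t'$ gives $(a'-t)f_j'(t)\le2f_j(a')$. ∎

**Proof of Theorem 1(a) and (b).** By Proposition 3.1 it suffices to prove $E\ge0$. Suppose not. Choose a disc $U\Subset\Omega$ such that $E<0$, $\nabla u\ne0$ and $u\ne a$ on $\overline U$.

Let $w_1,\dots,w_d$ be a basis of the Dirichlet kernel of $L$, possibly empty. Put $w_{d+1}=\partial_1u$ and $w_{d+2}=\partial_2u$. No $u_e$ has zero trace, so these $d+2$ functions are linearly independent. By (HW) they remain independent on $U$. Choose $\chi_i\in C_c^\infty(U)$ with $\int\chi_iw_l=\delta_{il}$.

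For $v$ near $u$ in $C(\overline\Omega)$, define $\chi(v)=\sum_{i=1}^{d+2}c_i(v)\chi_i$ by the conditions
$$c_i(v)=\int(v-u)w_i\quad(i\le d),\qquad\int v\,\nabla\chi(v)=0 .$$
The last condition is a linear system for $(c_{d+1},c_{d+2})$, with matrix near $-I$ and right-hand side $O(\|v-u\|_\infty^2)$. So these two coefficients are $O(\|v-u\|^2_\infty)$.

The compact map $K(v)=G(f(v)+\chi(v))$ fixes $u$. If $K'(u)\phi=\phi$, then
$$L\phi=\sum_{i\le d}\chi_i\int\phi\, w_i .$$
Testing with $w_l$, $l\le d$, gives $\int\phi w_l=0$. So $\phi$ lies in the kernel of $L$ and is orthogonal to it, and $\phi=0$. Thus $u$ is an isolated fixed point of $K$, of index $\pm1$.

Exhaust $\Omega$ by ovals $D_j$. Their Green operators $G_j$, extended by zero, converge in norm to $G$ on $C(\overline\Omega)$, because
$$|(G-G_j)\phi|\le\|\phi\|_\infty\,\sup_{\overline\Omega\setminus D_j}G1 .$$
Take $f_j$ from Lemma 5.2, with $t_1>\max u$. The compact maps $v\mapsto G_j(f_j(v)+\chi(v))$ converge to $K$ uniformly near $u$. By stability of the degree, they have fixed points $u^{(j)}$ converging uniformly to $u$.

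For large $j$, the function $u^{(j)}$ is positive on $\overline U$ and superharmonic in $D_j\setminus\overline U$. Hence it is positive in $D_j$ and smooth on $\overline{D_j}$. Moreover $\chi(u^{(j)})\to0$ smoothly. By the Lipschitz bound in Lemma 5.2 and Schauder estimates, $u^{(j)}\to u$ in $C^2(\overline U)$.

Form $N_{u^{(j)}}$ with $B_j$. For large $j$, its largest eigenvalue is bounded below on $\overline U$ by a fixed positive constant:

- If $u>a$ on $\overline U$, then $N_{u^{(j)}}\to N_u$ uniformly, and $\det N_u<0$.
- If $u<a$ on $\overline U$, then $\kappa<0$ there. The component of $N_{u^{(j)}}$ along its own level curve converges uniformly to $-\kappa q>0$.

This contradicts Lemma 5.1. ∎

## 6. Counting solutions

The next lemma uses the Minkowski combination of two solutions. This device is familiar from Borell's and Colesanti's proofs of Brunn–Minkowski inequalities for variational functionals.

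**Lemma 6.1.** *Under the hypotheses of Theorem 2(b), let $u\ne\tilde u$ be solutions with $\mu_1(u)\ge0$. Then $\mu_1(u)>0$ and $\tilde u\le u$.*

*Proof.* Define $W$ and $\tilde W$ with the same primitive of $(2F)^{-1/2}$. They have negative definite Hessians, and they tend to $-\infty$ at $\partial\Omega$ because $F\le Ct^2$ near $0$. So
$$W^*(\xi)=\max_x\,\big(W(x)-\xi\cdot x\big)$$
is smooth on $\mathbb R^2$. It has $D^2W^*=(-D^2W)^{-1}$, and $-\nabla W^*$ has range $\Omega$. The same holds for $\tilde W^*$.

By (2.2), both transforms are zeros of
$$\mathcal R[V]=(1+|\xi|^2)\,\mathfrak h(D^2V)-g(V-\xi\cdot\nabla V),$$
where
$$\mathfrak h(A)=\frac1{\operatorname{tr}A^{-1}}=\frac{\operatorname{tr}A}4-\frac{|A^\circ|^2}{2\operatorname{tr}A}$$
and $A^\circ$ is the traceless part of $A$. The function $\mathfrak h$ is concave on positive matrices, and it is affine on a segment only if the endpoints are proportional. Recall that $g$ is convex.

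Let $V_\varepsilon=(1-\varepsilon)W^*+\varepsilon\tilde W^*$. Then $\mathcal R[V_\varepsilon]$ is concave in $\varepsilon$ and vanishes at $0$ and $1$. So its derivative $\dot{\mathcal R}$ at $\varepsilon=0$ is nonnegative.

Let $u_\varepsilon$ be the function whose transform is $V_\varepsilon$. Then
$$\Delta u_\varepsilon+f(u_\varepsilon)=\frac{\sqrt{2F}}{\mathfrak h\,g}\;\mathcal R[V_\varepsilon].$$
Consequently the function
$$w=\partial_\varepsilon u_\varepsilon\big|_{\varepsilon=0}=\sqrt{2F(u)}\;(\tilde W^*-W^*)(\nabla W)$$
satisfies $Lw\le0$, and $Lw\equiv0$ only if $\dot{\mathcal R}\equiv0$.

By the definition of the transforms,
$$w(x)\le\sqrt{2F(u(x))}\,\big(\max\tilde W-W(x)\big)+q(x)\sup_{y\in\Omega}n(x)\cdot(y-x).$$
As $x\to\partial\Omega$, the first term tends to $0$ by dominated convergence. The second also tends to $0$, since $q$ is bounded by (3.5) and the convex superlevel sets exhaust $\Omega$. Testing $Lw\le0$ with $(w-\delta)_+$ and letting $\delta\to0$ gives
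$$w_+\in H^1_0(\Omega),\qquad Q(w_+,w_+)\le0 .$$
If $\mu_1(u)>0$, this forces $w\le0$. Then $\tilde W^*\le W^*$, that is, $\tilde u\le u$.

It remains to exclude $\mu_1(u)=0$. In that case $Lw\equiv0$. Indeed, if $w_+\ne0$, then $w_+$ is a positive multiple of $\varphi_1$, so $w=w_+$. Otherwise $w\equiv0$ or $w<0$. If $w<0$, Picone's identity gives
$$Q(\varphi,\varphi)\ge\int\varphi^2\,\frac{Lw}{w}\qquad\text{for }\varphi\in C_c^\infty(\Omega),$$
with nonnegative integrand. Letting $\varphi\to\varphi_1$ gives $Lw\equiv0$.

So $\dot{\mathcal R}\equiv0$, and both concave terms of $\mathcal R[V_\varepsilon]$ are affine in $\varepsilon$. In particular $D^2\tilde W^*=\ell(\xi)D^2W^*$ for a positive function $\ell$. Symmetry of third derivatives gives $D^2W^*\,(\partial_2\ell,-\partial_1\ell)^{\mathsf T}=0$, so $\ell$ is constant.

The gradients of $W^*$ and $\tilde W^*$ have the same bounded range. Hence $\ell=1$ and $\tilde W=W+c$, with $c\ne0$. By (2.2), $g(W+c)=g(W)$ throughout the range of $W$, which is a half-line. Being convex, $g$ is constant there. So $f$ is linear on $[0,\max u]$, necessarily with slope $\lambda_1$. This was excluded. ∎

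**Proof of Theorem 1(c).** First let $f$ be regular. The fixed points of $Gf$ in $C(\overline\Omega)$ are $0$ and the solutions. The total degree is $1$, since $f$ is bounded, and $0$ has index $1$, since $f'(0)=0$.

If some solution has $\mu_1=0$, it is the only solution, by Lemma 6.1. Otherwise Theorem 1(b) shows that all solutions are nondegenerate. They are then finite in number, and each has index $\operatorname{sign}\mu_1$. These indices sum to zero, and by Lemma 6.1 at most one is positive. In either case, two disjoint balls avoiding $0$ cannot have the same nonzero degree.

Now let $f$ satisfy (H). Suppose two solutions both have $\mu_1<0$, or both have $\mu_1>0$. By Theorem 1(b) they are nondegenerate and have the same index $\pm1$. The degrees of small balls around them are unchanged when $f$ is replaced by $f_j$ from Lemma 5.2, for large $j$. This contradicts the regular case. ∎

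**Proof of Theorem 2.** (a) For any solution,
$$Q(u,u)=\int_\Omega u\,\big(f(u)-uf'(u)\big)\le0 .$$
Equality would make $f(t)/t$ constant on $(0,\max u)$, and the constant would be $\lambda_1$. So every solution has $\mu_1<0$, and Theorem 1(b), (c) apply.

(b) If there is more than one solution, Lemma 6.1 excludes $\mu_1=0$. The claims now follow from Theorem 1(b), (c) and Lemma 6.1. ∎

## 7. Proofs of the corollaries

**Corollary 3.** For $f=\lambda(t-a)_+^p$ with $p\ge1$, we have $B=(t-a)/(p+1)$ on $(a,\infty)$, and $f(t)/t$ is nondecreasing. For $p>1$ a positive solution exists by the mountain pass theorem. So (b) follows from Theorem 2(a).

For existence in (a), follow [13] and maximize
$$\int\varrho\,G\varrho-\lambda^{-1}\int\varrho^2\qquad\text{over }\varrho\in L^2,\ \varrho\ge0,\ \int\varrho=I .$$
By (G) the first term is weakly continuous and at most $CI\|\varrho\|_2$. So a maximizer exists. It satisfies $\varrho=\lambda(G\varrho+c)_+$ for some constant $c$, and $v=G\varrho+c$ solves the problem.

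For uniqueness, test the equation with the first Dirichlet eigenfunction $\phi_1>0$ of $-\Delta$:
$$\lambda_1\int(v-c)\,\phi_1=\lambda\int v_+\phi_1 .$$
Since $v>c$ in $\Omega$, this shows that $c$ has the sign of $\lambda_1-\lambda$.

If $\lambda\le\lambda_1$, then $v>0$ and the problem is linear. So $v$ is determined up to a factor, which is fixed by $I$.

If $\lambda>\lambda_1$, then $u=(v-c)/|c|$ is a solution for $f=\lambda(t-1)_+$. It is unique by Theorem 2(a), and $I$ then determines $|c|$. The free boundary is $\{u=1\}$, so Theorem 1(a) applies to it. ∎

**Corollary 4.** By Theorem 2 it suffices to check that $B$ is convex. In the three cases, with $b=1$ in the second, $B(t)$ equals respectively
$$\int_0^1s^p\,\frac{t(1+t)}{1+st}\,ds,\qquad \frac t{r+1}+\Big(\frac1{p+1}-\frac1{r+1}\Big)\sum_{j\ge0}t^{1+j(r-p)},\qquad t-\int_0^\infty\frac{t\,e^{-s}}{1+st}\,ds .$$
Each expression is a sum or an integral of convex functions of $t$. ∎
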